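\documentclass[10pt,reqno]{amsart}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\setlist[enumerate]{label=(\roman*),leftmargin=1cm}
\numberwithin{equation}{section}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ii}{\sqrt{-1}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\Y}{\mathcal{Y}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\s}{\mathfrak{s}}
\newcommand{\z}{\mathfrak{z}}
\newcommand{\p}{\mathfrak{p}}
\newcommand{\kk}{\mathfrak{k}}
\newcommand{\aut}{\mathfrak{aut}}
\newcommand{\hor}{\mathrm{hor}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\LapV}{\Delta_{\mathcal V}}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\GL}{GL}
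\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\DF}{DF}
\DeclareMathOperator{\Fut}{Fut}
\DeclareMathOperator{\Ric}{Ric}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\title{Canonical metrics and stability of holomorphic fibrations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove the conjecture of Dervan and Sektnan that a polarised fibration with cscK fibres admits an optimal symplectic connection if and only if it is polystable. Both conditions are equivalent to slope polystability of the vector bundle formed by the semisimple parts of the fibrewise automorphism algebras, together with the vanishing of a Futaki invariant on their centres. The fibration need not be isotrivial, and it may have automorphisms. We also characterise semistable fibrations, and those admitting an extremal symplectic connection.
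\end{abstract}

\maketitle

\section{Introduction}

When the fibres of a holomorphic fibration have continuous automorphisms, a fibrewise constant scalar curvature K\"ahler (cscK) metric is far from unique, since it can be moved by a different automorphism in each fibre. The optimal symplectic connection equation of Dervan and Sektnan \cite{DS1},
\[
p\big(\LapV\Lambda_{\omega_B}\mu^*F_{\cH}+\Lambda_{\omega_B}\rho_{\cH}\big)=0,
\]
is designed to remove this freedom. On a projective bundle it is the Hermite--Einstein equation. In general it is the obstruction met in constructing cscK metrics on the total space in classes which make the fibres small.

Throughout, a \emph{fibration} $\pi\colon(X,H)\to(B,L)$ is a holomorphic submersion of connected projective manifolds with connected fibres, where $H$ is relatively ample and $L$ is ample. The base has dimension $n\geq1$ and the fibres have dimension $m\geq 1$. The fibration is \emph{relatively cscK} if some closed real $(1,1)$-form in $c_1(H)$ is cscK on every fibre. This is needed to pose the equation. By \cite[Lem.~3.8]{DS1} it holds whenever each $(X_b,H_b)$ admits a cscK metric and $\dim\Aut(X_b,H_b)$ is constant, which is the setting of the following conjecture.

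\begin{conjecture}[{\cite[Conj.~1.3]{DS2}}]\label{conj}
A fibration admits an optimal symplectic connection if and only if it is polystable.
\end{conjecture}

Dervan and Sektnan proved that a solution forces semistability \cite{DS2}. Hallam obtained polystability with respect to degenerations which are products on every fibre \cite{Hal}. In the other direction, Ortu \cite{Ort2} and Ortu--Sektnan \cite{OS} proved existence on stable fibrations which are small deformations of one already carrying a solution, the latter allowing $L$ to vary slightly. The closest global result is due to McCarthy \cite{McC1}. He showed that a fibre bundle associated to a principal bundle $P$, whose vertical automorphism group $\Aut_0(\pi)$ is trivial, admits a solution exactly when $P$ is Hermite--Einstein.

In this article we remove both of McCarthy's hypotheses and prove Conjecture \ref{conj}. As we show in Section \ref{sec3}, the reductive Lie algebras $\Lie\Aut(X_b,H_b)$ of the general fibres form a holomorphic vector bundle which extends over all of $B$. It splits as $\z\oplus\s$, where the centre $\z$ is flat and $\s$ has semisimple fibres. A holomorphic section $\zeta$ of $\z$ is a vector field on $X$, and we write $\Fut(\zeta)$ for the coefficient of $j^{n-1}$ in its classical Futaki invariant with respect to $jL+H$.

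\begin{theorem}\label{main}
Let $\pi\colon(X,H)\to(B,L)$ be a relatively cscK fibration, and let $\omega_B\in c_1(L)$ be any K\"ahler metric. The following are equivalent.
\begin{enumerate}
\item There is an optimal symplectic connection in $c_1(H)$.
\item The fibration is polystable.
\item The vector bundle $\s$ is slope polystable, and $\Fut$ vanishes on $H^0(B,\z)$.
\end{enumerate}
Moreover, the fibration is semistable if and only if $\s$ is slope semistable and $\Fut$ vanishes on $H^0(B,\z)$.
\end{theorem}

We do not assume that $\dim\Aut(X_b,H_b)$ is constant, so the theorem covers more fibrations than the conjecture does (see Example \ref{ex:jump}). The extremal version of the equation, which \cite{McC1} relates to Yang--Mills connections for fibre bundles with Fano fibre, also has a complete answer.

\begin{theorem}\label{extremal}
A relatively cscK fibration admits an extremal symplectic connection if and only if $\s$ is a direct sum of slope stable bundles.
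\end{theorem}

For fibre bundles we obtain the following. When $\Aut_0(\pi)$ is trivial the group $G$ has no non-trivial characters, and this is the theorem of \cite{McC1}.

\begin{corollary}\label{isotrivial}
Let $(Y,H_Y)$ admit a cscK metric, with $H_Y$ linearised for $G=\Aut_0(Y,H_Y)$, and let $P\to B$ be a holomorphic principal $G$-bundle. Then $P\times_G(Y,H_Y)$ admits an optimal symplectic connection, or equivalently is a polystable fibration, if and only if $P$ is polystable and $\deg(P\times_\chi\CC)=0$ for every character $\chi$ of $G$.
\end{corollary}

Combining Theorem \ref{main} with the construction of \cite[Thm.~1.2]{DS1} gives a criterion for the total space.

\begin{corollary}\label{total}
Suppose that the fibres are cscK with $\dim\Aut(X_b,H_b)$ constant, that $c_1(L)$ contains a cscK metric twisted by the Weil--Petersson form, and that $(X,H)$ and the moduli map have discrete automorphism groups. If $\s$ is polystable, then $jL+H$ admits a cscK metric for all $j\gg0$. If $\s$ is not semistable, then it admits none for $j\gg0$.
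\end{corollary}

The proof has an analytic and an algebraic half. In Section \ref{sec3} we show that the equation decouples into the Hermite--Einstein equation on $\s$ and a linear Poisson equation on $\z$, however the complex structure of the fibres varies. This extends the computation of \cite{McC1}; a principal bundle formalism for non-isotrivial fibrations is raised as a future direction in \cite{McC2}. In Section \ref{sec4} we compute the invariant of the degeneration attached to a filtration, extending the formula of Ross and Thomas for projective bundles \cite{RT}. Degenerations of this kind appear for fibre bundles in \cite{Hal}. We then show that any degeneration with vanishing invariants comes from a filtration away from codimension two.

For this last step we use three earlier ideas. Donaldson's bound on the Calabi functional is applied adiabatically as in \cite{DS2}, we cut the base by hyperplanes as Hattori does \cite{Hat}, and we lower the Donaldson--Futaki invariant by a normalised base change as Li and Xu do \cite{LX}. Here the base change is ramified along $B$ as well as in the parameter of the degeneration.

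\subsection{Outlook}
We do not treat Ortu's more general equation for strictly K-semistable fibres \cite{Ort1}, nor singular fibres or transcendental classes. Ortu's equation differs from ours by a moment map term, so the results of Section \ref{sec3} suggest comparing it with a vortex equation. One should not expect to replace our hypothesis on the fibres by K-polystability, in view of the counterexample to the classical Yau--Tian--Donaldson conjecture in \cite{Liu}.

\section{Preliminaries}

We write $dd^c=\frac{\ii}{2\pi}\partial\bar\partial$ and $x^{[k]}=x^k/k!$. Laplacians are non-negative, so $\Delta=-\Lambda_\omega dd^c$. A Zariski open set is \emph{big} if its complement has codimension at least two. All the conditions in our theorems are unchanged when $H$ is replaced by a power. We therefore assume that $H$ is relatively very ample and that its positive powers have no higher cohomology on the fibres, and we put $V=\pi_*H$.

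\subsection{Optimal symplectic connections}

Let $(Y,H_Y)$ be a polarised manifold of dimension $m$, and let $h$ be a Hermitian metric on $H_Y$ with positive curvature $\omega=-dd^c\log h$. Let $\aut(Y,H_Y)$ be the Lie algebra of the group of automorphisms of the line bundle $H_Y$ covering automorphisms of $Y$. It contains the generator $\id$ of the scalars, and the quotient by $\id$ is $\Lie\Aut(Y,H_Y)$. Viewing $\xi\in\aut(Y,H_Y)$ as a holomorphic vector field on the total space of $H_Y$, set
\[
u_\xi=\xi\big(\log|\cdot|_h^2\big)\in C^\infty(Y,\CC).
\]
Then $\xi\mapsto u_\xi$ is an isomorphism onto the space of complex holomorphy potentials, and $u_{\id}=1$. When $u_\xi$ is real,
\begin{equation}\label{variation}
\frac{d}{dt}\Big|_{t=0}\log (e^{t\xi/2})^*h=u_\xi,\qquad
\frac{d}{dt}\Big|_{t=0}\log (e^{t\xi/2})^*\omega^m=\Delta u_\xi .
\end{equation}
If $\omega$ is cscK, the Matsushima--Lichnerowicz theorem says that $\aut(Y,H_Y)$ is the complexification of $\{\xi:\operatorname{Re}u_\xi=0\}$, which is the Lie algebra of the compact stabiliser of $h$.

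Now consider a fibration, and let $\Lambda$ denote contraction with $\omega_B$. A Hermitian metric $h$ on $H$ is \emph{relatively cscK} if its curvature $\omega$ is cscK on every fibre. Every fibrewise cscK form in $c_1(H)$ arises in this way. The scalar curvature $S$ of the fibres is a topological constant. The $\omega$-orthogonal complement of the vertical tangent bundle $\mathcal V$ is a horizontal distribution. Let $\rho$ be the curvature of the induced metric on $\det\mathcal V$, let $\LapV$ be the fibrewise Laplacian, and put
\[
\theta_h=\LapV\Lambda\omega_{\hor}+\Lambda\rho_{\hor}.
\]
The form $\omega_{\hor}$ differs from the symplectic curvature $\mu^*F_{\cH}$ by a form on the base \cite[Lem.~3.2]{DS1}, so $\theta_h$ is the function in the introduction. By \cite[Cor.~4.6]{DS1},
\begin{equation}\label{expansion}
S(j\omega_B+\omega)=S+j^{-1}\big(S(\omega_B)+\theta_h\big)+O(j^{-2}),
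\end{equation}
and this expansion fixes the sign of $\LapV$ in the equation. It follows by expanding the volume form. It holds for any relatively K\"ahler $\omega$, locally uniformly in $\omega$, if $S$ is read as the fibrewise scalar curvature. We write $\bar S_j=S+j^{-1}S_1+O(j^{-2})$ for the average of the left-hand side.

Let $C_E^\infty$ be the space of smooth real functions on $X$ which are mean-zero holomorphy potentials on every fibre, and let $p$ be the $L^2$-projection onto it. We will see that $p$ is well defined even if $\dim\Aut(X_b,H_b)$ jumps.

\begin{definition}[\cite{DS1}]
A fibrewise cscK form $\omega$ is an \emph{optimal symplectic connection} if $p\theta_h=0$. It is an \emph{extremal symplectic connection} if $p\theta_h$ is the fibrewise potential of a global vertical holomorphic vector field.
\end{definition}

\subsection{Stability of fibrations}

Let $(\Y,\cL)$ be a test configuration for a polarised manifold of dimension $N$ with average scalar curvature $\bar S$. Let $a_0k^N+a_1k^{N-1}+\cdots$ and $b_0k^{N+1}+b_1k^N+\cdots$ be the dimension and total weight of $H^0(\Y_0,\cL^k)$, and set $\DF=2(b_0a_1-b_1a_0)/a_0$. As in \cite{BHJ}, the degeneration given by a decreasing filtration has weight $i$ on $\gr^i$. We use the following results.

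\begin{enumerate}[label=(K\arabic*)]
\item Normalisation does not increase $\DF$. If $\Y$ is normal, then $\DF=\bar S\,\cL^{[N+1]}+K_{\bar\Y/\PP^1}\cdot\cL^{[N]}$ on the compactification $\bar\Y\to\PP^1$ \cite[Props.~3.12, 3.15]{BHJ}.
\item If $\Y_0$ is smooth and $\xi$ generates the action on it, then $\DF$ is the classical Futaki invariant $\int_{\Y_0}u_\xi(\bar S-S(\omega))\,\omega^{[N]}$, which is independent of the metric \cite[\S2.2]{Don02}.
\item If the weights on $H^0(\Y_0,\cL^k)$ are at most $Ak$ in absolute value, then every K\"ahler metric $\omega$ in the class of the polarisation satisfies $\DF\geq-c_NA\,a_0^{1/2}\|S(\omega)-\bar S\|_{L^2}$, where $c_N$ depends only on $N$ \cite[Thm.~2]{Don05}.
\item On a cscK manifold $\DF\geq0$, and a normal test configuration has $\DF=0$ exactly when it is a product \cite{BDL}.
\end{enumerate}

A \emph{fibration degeneration} is a variety $\X$, projective over $B\times\CC$, together with a $\CC^*$-action covering the standard action on $\CC$ and the trivial action on $B$, a linearised relatively ample line bundle $\cH$, and an identification over $B$ of $(\X_1,\cH_1)$ with $(X,H^k)$ for some $k$. In \cite{DS2} these are presented as closures of $\CC^*\cdot X$ in the projectivisation of a degeneration of the bundle $\pi_*H^k$. Every degeneration takes that form once $\cH$ is replaced by a power. Replacing $H$ by $H^k$, we will assume $k=1$. A $\CC^*$-action on $(X,H)$ over $B$ induces a \emph{product} degeneration, with total space $X\times\CC$. Define $W_0$ and $W_1$ by
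\[
\DF(\X,jL+\cH)=j^nW_0(\X)+j^{n-1}W_1(\X)+O(j^{n-2}).
\]

\begin{definition}[\cite{DS2,Hal}]\label{def:stab}
The fibration is \emph{semistable} if every degeneration has $W_0\geq0$, and has $W_1\geq0$ when $W_0=0$. It is \emph{polystable} if, in addition, every degeneration with $W_0=W_1=0$ normalises to a product over a big open subset of $B$.
\end{definition}

Suppose that $\X$ is normal. Twisting the linearisation by a rational character does not change $\DF$, and we use this to arrange $\cH_b^{m+1}=0$ on the general compactified fibre $\bar\X_b$. Expanding (K1) in $j$ then gives
\begin{equation}\label{W1}
W_0=L^{[n]}\DF(\X_b,\cH_b),\qquad
W_1=L^{[n-1]}\cdot\big(S\,\cH^{[m+2]}+K_{\bar\X/B\times\PP^1}\cdot\cH^{[m+1]}\big).
\end{equation}
Indeed, the terms involving $S_1$ and $K_B$ are multiples of $\cH_b^{m+1}$. Let $C\subset B$ be a general complete intersection curve, of class $aL^{[n-1]}$ (take $C=B$ if $n=1$). By Bertini's theorem the restriction $\X_C$ is a normal degeneration of $X_C\to C$, and by adjunction
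\begin{equation}\label{restrict}
W_1(\X_C)=a\,W_1(\X).
\end{equation}

\subsection{Hermite--Einstein bundles}

Degrees of sheaves are taken against $L^{[n-1]}$. A vector bundle has a Hermite--Einstein metric if and only if it is polystable \cite{Don87,UY}, and holomorphic sections of a Hermite--Einstein bundle of degree zero are parallel. Semistability is preserved by tensor products modulo torsion, by finite pullback between smooth curves, and by restriction to general complete intersection curves of large degree \cite[\S\S3.1, 3.2, 7.2]{HL}.

Let $\s$ be a holomorphic bundle of semisimple Lie algebras, with Killing form $\kappa$. Since $\kappa$ identifies $\s$ with its dual, $\deg\s=0$. Let $N^\mu$ and $N^{>\mu}$ be the terms of its Harder--Narasimhan filtration with slopes at least $\mu$ and greater than $\mu$. As observed by Atiyah and Bott \cite[\S10]{AB}, the tensor product theorem and self-duality give
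\begin{equation}\label{HN}
[N^\mu,N^\nu]\subset N^{\mu+\nu},\qquad (N^\mu)^\perp=N^{>-\mu}.
\end{equation}

A smooth family of compact real forms of $\s$ defines a Hermitian metric $-\kappa(\xi,\bar\eta)$, which we call a \emph{Cartan metric}. Its Chern connection preserves the bracket, so its curvature satisfies $\frac{\ii}{2\pi}F=\ad R$ for an $\s$-valued $(1,1)$-form $R$. The next lemma is a form of the Hitchin--Kobayashi correspondence for principal bundles \cite{RS,AnB}. We include a proof because our structure group may be disconnected.

\begin{lemma}\label{cartan}
The bundle $\s$ has a Cartan metric with $\Lambda R=0$ if and only if it is polystable. It has one with $\Lambda R$ holomorphic if and only if it is a direct sum of stable bundles.
\end{lemma}

\begin{proof}
If $\Lambda R$ is holomorphic, then $\ad\Lambda R$ is holomorphic and Hermitian, hence parallel, and its eigenbundles are Hermite--Einstein. This gives both forward implications.

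Conversely, let $\s$ be a direct sum of stable bundles. Then there is a holomorphic endomorphism $D$ preserving the $N^\mu$ and acting as $\mu$ on $\gr^\mu=N^\mu/N^{>\mu}$. By \eqref{HN}, $\gr\s_b$ is a graded Lie algebra, and its Killing form is induced by $\kappa$ and is non-degenerate. Its grading derivation is therefore $\ad\xi_0$ for some $\xi_0\in\gr^0$. Define $\xi\in H^0(B,\s)$ by $\kappa(\xi,x)=\tr(D\ad x)$. For $x\in N^0$ this trace can be computed on $\gr\s$, where it is the pairing of $\xi_0$ with the class of $x$. Hence $\xi$ lies in $N^0$ and lifts $\xi_0$. The eigenbundles $\s^\mu\cong\gr^\mu$ of $\ad\xi$ are thus polystable of slope $\mu$, and $[\s^\mu,\s^\nu]\subset\s^{\mu+\nu}$. If $\s$ is polystable, then $\xi=0$.

Give each $\s^\mu$ a Hermite--Einstein metric. The bracket is a holomorphic section of the bundle $\bigoplus\Hom(\s^\mu\otimes\s^\nu,\s^{\mu+\nu})$, whose summands are Hermite--Einstein of degree zero, so it is parallel. The holonomy at $b$ then lies in a compact subgroup of $\Aut(\s_b)$, and preserves a compact real form by Cartan's fixed point theorem. Parallel transport of this form gives a parallel Cartan metric. It has the same Chern connection, so $\Lambda R$ is a constant multiple of $\xi$.
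\end{proof}

\section{Relatively cscK fibrations}\label{sec3}

From now on $\pi$ is relatively cscK. Let $B^\circ\subset B$ be the Zariski open set on which $\dim\aut(X_b,H_b)$ is smallest.

\subsection{The bundle of fibrewise automorphisms}

The Lie algebra $\aut(X_b,H_b)\subset\End V_b$ is the stabiliser of the equations of $X_b\subset\PP(V_b)$ of some fixed large degree. These algebras are therefore the kernels of a map of vector bundles, and they form a holomorphic subbundle $\g\subset\End V$ over $B^\circ$.

\begin{lemma}\label{bundle}
The subbundle $\g$ extends to a holomorphic subbundle over $B$, with $\g_b\subset\aut(X_b,H_b)$. There is a connected reductive group $G\subset\GL(r,\CC)$ such that $V$ has local holomorphic trivialisations in which $\g$ is constant and equal to $\Lie G$. For each relatively cscK metric $h$, the spaces $\kk_h=\{\xi\in\g:\operatorname{Re}u_\xi=0\}$ form a smooth family of Lie algebras of maximal compact subgroups.
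\end{lemma}

\begin{proof}
Give $V$ the $L^2$ metric of $h$. For $b\in B^\circ$, the Matsushima--Lichnerowicz theorem shows that $\g_b$ is closed under taking adjoints, and that $\kk_{h,b}$ is its skew-Hermitian part. The Hermitian orthogonal complement of $\g$ in $\End V$ is then also its complement for the complex bilinear form $\tr(\xi\eta)$. So the orthogonal projection $Q$ onto $\g$ is holomorphic over $B^\circ$. It is bounded, and hence extends to a holomorphic self-adjoint projection over $B$. We extend $\g$ as its image. By continuity, $\g_b\subset\aut(X_b,H_b)$ for all $b$, and $\kk_{h,b}$ is still the skew-Hermitian part of $\g_b$.

Being holomorphic and self-adjoint, $Q$ is parallel. Parallel transport in $V$ therefore conjugates the pairs $(\g_b,\kk_{h,b})$ into one another. In a local holomorphic frame, $b\mapsto\g_b$ is thus a holomorphic map into a single $\GL(r,\CC)$-orbit in a Grassmannian. It lifts locally to $\GL(r,\CC)$, which gives the trivialisations.
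\end{proof}

We call these trivialisations \emph{adapted}, and write $G_b\subset\GL(V_b)$ for the connected group with Lie algebra $\g_b$. In an adapted trivialisation over $U$, the group $G$ acts holomorphically on $(X,H)|_U$, preserving each fibre. Define bilinear forms on $\g_b$ by
\[
q_0(\xi,\eta)=\int_{X_b}u_\xi u_\eta\,\omega^{[m]},\qquad
q(\xi,\eta)=\int_{X_b}u_\xi\,\LapV u_\eta\,\omega^{[m]}.
\]
The first is essentially the form of Futaki and Mabuchi \cite{FM}. The second governs the equation, and it matters that it too is topological.

\begin{lemma}\label{forms}
The forms $q_0$ and $q$, and the functional $\xi\mapsto\int_{X_b}u_\xi\,\omega^{[m]}$, are independent of $h$, $G$-invariant, and locally constant in adapted trivialisations. The functional is rational on generators of one-parameter subgroups.
\end{lemma}

\begin{proof}
By \eqref{variation}, the equivariant first Chern forms of $H_b$ and $-K_{X_b}$ are $\omega+u_\xi$ and $\rho+\LapV u_\xi$. The equivariant Riemann--Roch theorem \cite[Ch.~8]{BGV} and the constancy of the scalar curvature give, on $H^0(X_b,H_b^k)$,
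\begin{align*}
\tr\xi&=k^{m+1}\int_{X_b}u_\xi\,\omega^{[m]}+O(k^m),\\
\tr\xi^2&=k^{m+2}q_0(\xi,\xi)+k^{m+1}\Big(\frac S2\,q_0(\xi,\xi)+q(\xi,\xi)\Big)+O(k^m).
\end{align*}
These hold for $\xi\in\kk_h$, and hence for all $\xi$ by complexification. The left-hand sides depend only on the representations of $G$ on the fibres of $\pi_*H^k$. As $G$ is reductive, their characters are locally constant in $b$. For the generator of a one-parameter subgroup, $\tr\xi$ is an integer-valued polynomial in $k$, which gives the last claim.
\end{proof}

Let $\s=[\g,\g]$, and let $\z$ be the part of the centre of $\g$ on which $\int_{X_b}u_\xi\,\omega^{[m]}=0$. By invariance, the decomposition
\[
\g=\cO_B\,\id\oplus\z\oplus\s
\]
is orthogonal for $q$ and $q_0$, and $\z\oplus\s$ consists of the elements with mean-zero potential. Both forms are positive definite on $\ii\,\kk_h\cap(\z\oplus\s)$.

The generators of central one-parameter subgroups span a local system $\z_\QQ\subset\z$ with $\z=\z_\QQ\otimes\cO_B$, and $\z_\RR=\ii\,\kk_h\cap\z$ for every $h$. The monodromy preserves a lattice and the form $q$, so it is finite, and $H^0(B,\z)=H^0(B,\z_\QQ)\otimes\CC$. On each simple factor of $\s_b$, the forms $q$ and $q_0$ are positive multiples of the Killing form. Grouping the factors by these multiples, Lemma \ref{forms} gives a global decomposition into holomorphic ideals
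\[
\s=\bigoplus_\alpha\s_\alpha,\qquad q=c_\alpha\kappa\ \text{ and }\ q_0=c'_\alpha\kappa\ \text{ on }\s_\alpha,
\]
with constants $c_\alpha,c'_\alpha>0$.

The space $C^\infty_E$ consists of the functions $u_\eta$ with $\eta$ a smooth section of $\ii\,\kk_h\cap(\z\oplus\s)$. Indeed, a function in $C_E^\infty$ agrees with its fibrewise projection onto this subbundle over $B^\circ$, and so everywhere. In particular $p$ is this fibrewise projection.

\subsection{Induced Hermite--Einstein structures}

A relatively cscK metric $h$ induces, through $\kk_h\cap\s$, a Cartan metric on $\s$, whose curvature form we denote by $R_h$. If $g$ is a smooth section of the bundle of groups $G_b$, then the fibrewise pullback $g^*h$ is again relatively cscK, and $\kk_{g^*h}=\Ad_{g^{-1}}\kk_h$. By the Cartan decomposition, any smooth family of compact real forms of $\s$ equals $\Ad_{e^{-\sigma/2}}(\kk_h\cap\s)$ for a unique smooth section $\sigma$ of $\ii\,\kk_h\cap\s$. Hence \emph{every Cartan metric on $\s$ is induced by some $g^*h$}.

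Apply this to a constant family in an adapted trivialisation. We find that locally $h=g^*h_0$, where $g\colon U\to G$ is smooth, and $h_0$ is relatively cscK and invariant under a fixed maximal compact subgroup $K\subset G$. Let $\dagger$ be the antiholomorphic anti-involution of $G$ which is inversion on $K$, and put
\[
R_g=\frac{\ii}{2\pi}\bar\partial\big((g^\dagger g)^{-1}\partial(g^\dagger g)\big),\qquad
\Theta_h(\xi)=\int_{X_b}u_\xi\,\theta_h\,\omega^{[m]}\quad(\xi\in\g_b).
\]
Thus $\omega$ is optimal exactly when the section $\Theta_h$ of $\g^*$ vanishes on $\z\oplus\s$.

\begin{proposition}\label{key}
With this notation, $\Theta_{h_0}$ vanishes on $\s$, and
\[
\Theta_h(\xi)=\Theta_{h_0}(\xi)+2q(\xi,\Lambda R_g)\qquad\text{for all }\xi\in\g.
\]
\end{proposition}

\begin{proof}
The group $K$ acts holomorphically on $X|_U$ preserving $h_0$, and so it preserves $\theta_{h_0}$. The linear form $\Theta_{h_0}$ is therefore $K$-invariant at each point. Hence it is $G$-invariant and vanishes on $\s$.

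Multiplying $g$ on the left by a smooth $K$-valued map changes neither side of the formula. If $\gamma\colon U\to G$ is holomorphic, then it acts as a biholomorphism over $U$, and so $\Theta_{\gamma^*h}(\xi)=\Theta_h(\Ad_\gamma\xi)$. Also $R_{g\gamma}=\Ad_{\gamma^{-1}}R_g$. Since $q$ and $\Theta_{h_0}$ are invariant, the formulae for $g$ and $g\gamma$ are equivalent.

Fix $b\in U$ and coordinates $z$ centred at $b$. A constant $\gamma$ makes $g^\dagger g=1$ at $b$. The linear term of $g^\dagger g$ is then $\sum(A_iz_i+A_i^\dagger\bar z_i)$ with $A_i\in\Lie G$, and $\gamma=\exp(-\sum A_iz_i)$ removes it. We may therefore assume $g=e^{\sigma/2}$, where $\sigma$ takes values in $\ii\Lie K$ and $\sigma=O(|z|^2)$. Then $R_g=-dd^c\sigma$ at $b$, and \eqref{variation} gives
\[
\log(h/h_0)=u_\sigma+O(|z|^4),\qquad
\log\big(\omega_{\mathcal V}^m/\omega_{0,\mathcal V}^m\big)=\LapV u_\sigma+O(|z|^4).
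\]
Both functions vanish to second order along $X_b$, so at points of $X_b$ their complex Hessians have only $dz\wedge d\bar z$ components. The two horizontal distributions thus agree along $X_b$, and there
\[
\omega_{\hor}=\omega_{0,\hor}+u_{R_g},\qquad \rho_{\hor}=\rho_{0,\hor}+\LapV u_{R_g}.
\]
Hence $\theta_h=\theta_{h_0}+2\LapV u_{\Lambda R_g}$ on $X_b$, where also $h=h_0$. Integrating against $u_\xi$ gives the formula.
\end{proof}

The $\s$-component of $R_g$ is $R_h$. Multiplying $g$ by a central factor $e^{\tau/2}$, with $\tau$ real, adds $-dd^c\tau$ to $R_g$. Finally $q(\id,\cdot)=0$. These three facts give the following global statements.

\begin{corollary}\label{decouple}
Let $h$ be relatively cscK.
\begin{enumerate}
\item For $\xi\in\s$, we have $\Theta_h(\xi)=2q(\xi,\Lambda R_h)$.
\item For $\tau\in C^\infty(B,\z_\RR)$, the metric $h'=(e^{\tau/2})^*h$ induces the same Cartan metric as $h$, and $\Theta_{h'}=\Theta_h+2q(\cdot,\Delta_B\tau)$.
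\item We have $\Theta_{g^*h}(\id)=\Theta_h(\id)$ for every smooth section $g$ of the bundle of groups.
\end{enumerate}
\end{corollary}

\subsection{Induced optimal symplectic connections}

For $\xi\in H^0(B,\z\oplus\s)$ define
\[
\Fut(\xi)=-\int_B\Theta_h(\xi)\,\omega_B^{[n]}.
\]
The function $u_\xi$ is a holomorphy potential for $j\omega_B+\omega$, and it has mean zero on the fibres. By \eqref{expansion}, the classical Futaki invariant of $\xi$ on $(X,jL+H)$ is therefore $j^{n-1}\Fut(\xi)+O(j^{n-2})$. In particular $\Fut$ does not depend on $h$ or on $\omega_B\in c_1(L)$. By (K2), if $\xi$ generates a $\CC^*$-action, then $\Fut(\xi)$ is the invariant $W_1$ of the product degeneration.

\begin{proposition}\label{analytic}
Conditions (i) and (iii) of Theorem \ref{main} are equivalent, and Theorem \ref{extremal} holds.
\end{proposition}

\begin{proof}
Write $p\theta_h=u_\eta$ with $\eta=\eta_\z+\sum\eta_\alpha$, so that $q_0(\eta,\cdot)=\Theta_h$ on $\z\oplus\s$. Corollary \ref{decouple}(i) gives
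\begin{equation}\label{eta}
\eta_\alpha=\frac{2c_\alpha}{c'_\alpha}\,(\Lambda R_h)_\alpha .
\end{equation}
If $\omega$ is optimal, then $\Lambda R_h=0$ and $\Fut=0$. If $\omega$ is extremal, then $\Lambda R_h$ is holomorphic. By Lemma \ref{cartan}, the stated conditions are necessary.

Conversely, choose $h$ inducing the Cartan metric provided by Lemma \ref{cartan}. On the flat Euclidean bundle $(\z_\RR,q)$, the image of $\Delta_B$ is the orthogonal complement of the parallel sections. By Corollary \ref{decouple}(ii), we can therefore make $\Theta_h|_\z$ parallel without changing the Cartan metric. Then $\eta_\z$ is parallel, since $q_0$ is, and so $\eta$ is holomorphic and $\omega$ is extremal. Moreover $\Fut(\eta_\z)=-\int_Bq_0(\eta_\z,\eta_\z)\,\omega_B^{[n]}$. So if $\Fut$ vanishes on $H^0(B,\z)$, then $\eta_\z=0$. If in addition $\s$ is polystable, then $\eta=0$ by \eqref{eta}.
\end{proof}

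\begin{proof}[Proof of Corollary \ref{isotrivial}, given Theorem \ref{main}]
Here $\z\oplus\s\cong\ad P$ with $\z$ trivial, and $P$ is polystable exactly when $\ad P$ is \cite[Cor.~3.8]{AnB}, that is, when $\s$ is. Fix a cscK metric on $Y$ and a reduction of $P$ to its isometry group in $G$, with Chern connection $A$. These induce a relatively cscK metric $h$. In Proposition \ref{key} we may take $h_0$ to be pulled back from $Y$, so that $\theta_{h_0}=0$. Thus
\[
\Fut(\zeta)=-2\int_Bq\Big(\zeta,\frac{\ii}{2\pi}\Lambda F_A\Big)\,\omega_B^{[n]}.
\]
As $\zeta$ runs over the centre, $q(\zeta,\cdot)$ runs over the invariant linear forms on $\Lie G$, and these are spanned by the differentials of characters. By Chern--Weil theory, $\Fut$ vanishes on $H^0(B,\z)$ exactly when every $P\times_\chi\CC$ has degree zero.
\end{proof}

\begin{example}
Let $Y$ be the anticanonically polarised del Pezzo surface of degree six, so that $G=(\CC^*)^2$ and $P$ is a pair of line bundles. Every such $P$ is Hermite--Einstein, but $P\times_GY$ admits an optimal symplectic connection only when both line bundles have degree zero.
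\end{example}

\begin{example}\label{ex:jump}
Let $\Sigma$ be a curve of genus at least two with Jacobian $B$, and let $\mathcal P$ be the Poincar\'e bundle, normalised to be trivial on $\{x\}\times B$. Take $X=\PP(\cO\oplus\mathcal P)\to B$ and $H=K_\Sigma-K_{X/\Sigma\times B}$. A metric on $\mathcal P$ which is flat on each $\Sigma\times\{b\}$ shows that this fibration is relatively cscK. The connected automorphism group of the fibre jumps from $\CC^*$ to $\operatorname{PGL}(2,\CC)$ at $b=0$. We have $\s=0$ and $\z=\cO_B$. The involution $b\mapsto-b$ preserves $c_1(L)$ and lifts to $(X,H)$, acting by $-1$ on $H^0(B,\z)$. So $\Fut=0$, and there is an optimal symplectic connection for every $L$.
\end{example}

\section{Stability}\label{sec4}

\subsection{Induced degenerations}

The \emph{weight filtration} of a one-parameter subgroup of $\GL(V_b)$ has as its $i$th term the sum of the weight spaces of weight at least $i$.

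\begin{definition}
A \emph{$G$-filtration} is a finite decreasing filtration $(F^i)_{i\in\mathbb Z}$ of $V$ by saturated subsheaves, whose general fibre is the weight filtration of a one-parameter subgroup of $G_b$. We write $\X_F$ for the normalisation of the closure of $X\times\CC^*$ in the projectivisation of the Rees module $\bigoplus_it^{-i}F^i$.
\end{definition}

Let $U_F$ be the big open set on which the $F^i$ are subbundles. The group $G$ has finitely many conjugacy classes of one-parameter subgroups with given weights on $\CC^r$. The weight filtrations in each class form a closed $G$-orbit in the flag variety, since their stabilisers are parabolic. In an adapted trivialisation near any point of $U_F$, the map $b\mapsto F_b$ therefore takes values in one such orbit, and it lifts locally to $G$. So \emph{near each point of $U_F$ there is an adapted trivialisation in which $F$ is the weight filtration of a fixed one-parameter subgroup $\lambda$ of $G$}. This has three consequences.

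First, over $U_F$ the degeneration $\X_F$ is locally the product degeneration of $\lambda$. Its central fibre $X^0\subset\PP(\gr V)$ is locally isomorphic to $X$ over $U_F$. The bundles attached to $X^0$ are $\z$ and $\gr\s=\bigoplus\gr\s_\alpha$, with the same constants $c_\alpha$. Here $\s$ is filtered by the saturated subsheaves
\[
F^i\s=\{\eta\in\s:\eta F^a\subset F^{a+i}\text{ for all }a\}=\bigoplus_\alpha F^i\s_\alpha .
\]

Second, the central component of the generator $\xi$ of $\lambda$ depends only on $F$. Indeed $\tr(\xi x)=\sum_i i\tr(x|_{\gr^iV})$ for central $x$, and the trace form is non-degenerate on the centre and makes it orthogonal to $\s$. The $\z$-components of the local generators therefore define an element $\zeta_F$ of $H^0(U_F,\z_\QQ)=H^0(B,\z_\QQ)$.

Third, fix a relatively cscK metric $h$. A maximal compact subgroup acts transitively on each closed orbit above, so $F_b$ is the weight filtration of a one-parameter subgroup with generator $\xi_{h,b}\in\ii\,\kk_{h,b}$. This operator equals $i$ on the $L^2$-orthogonal complement of $F^{i+1}_b$ in $F^i_b$, so $\xi_h$ is smooth on $U_F$. Its eigenspaces give a smooth isomorphism $V\cong\gr V$ which maps each $X_b$ biholomorphically onto $X^0_b$. In particular $X^0$ carries a relatively cscK metric.

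\begin{proposition}\label{weight}
For every $G$-filtration, $W_0(\X_F)=0$ and
\[
W_1(\X_F)=\Fut(\zeta_F)-2\sum_\alpha c_\alpha\sum_i\deg F^i\s_\alpha .
\]
\end{proposition}

The inner sums are finite because $\deg\s_\alpha=0$.

\begin{proof}
The general fibre of $\X_F$ over $B$ is a product test configuration, so $W_0=0$ by (K4). By \eqref{restrict}, all the terms of the formula are multiplied by the same positive number on restriction to a general complete intersection curve, which lies in $U_F$. So we may assume that $B=U_F$ is a curve.

Then $X^0\to B$ is a relatively cscK fibration. The action on it is generated by $e\cdot\id+\zeta_F+\xi'$, where $e\in\QQ$ and $\xi'\in H^0(B,\gr\s)$ acts as $i$ on $\gr^i\s$. By (K2),
\[
W_1(\X_F)=\Fut_{X^0}(\zeta_F)+\Fut_{X^0}(\xi').
\]
A multiple of $\zeta_F$ generates a $\CC^*$-action on $(X,H)$ preserving $F$, and hence an action on $(\X_F,\cH)$ preserving the fibres over $\CC$. By flatness, its weights on sections of high powers of $jL+\cH$ are the same on $X$ and on $X^0$. Hence $\Fut_{X^0}(\zeta_F)=\Fut(\zeta_F)$.

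For the second term, Corollary \ref{decouple}(i) on $X^0$ gives
\[
\Fut_{X^0}(\xi')=-2\sum_\alpha c_\alpha\int_B\tr_{\gr\s_\alpha}\big(\ad\xi'\circ\ad R\big).
\]
Since $\ad\xi'$ is holomorphic, each integral is unchanged if $\ad R$ is replaced by the curvature form of any other Hermitian metric on $\gr\s_\alpha$. A direct sum metric gives the value $\sum_ii\deg\gr^i\s_\alpha=\sum_i\deg F^i\s_\alpha$.
\end{proof}

\subsection{Parabolic subsheaves}

A parabolic subalgebra $\p$ of a semisimple Lie algebra has a canonical filtration
\[
\p^0=\p,\qquad\p^1=\p^\perp,\qquad\p^{i+1}=[\p^1,\p^i],\qquad\p^{-i}=(\p^{i+1})^\perp\qquad(i\geq1).
\]
This is the weight filtration of the sum of the fundamental coweights dual to the simple roots outside a Levi factor. That element is unique up to conjugation by the parabolic subgroup. For $\p\subset\s_b$, a fixed multiple $d$ of it generates a one-parameter subgroup of $[G_b,G_b]$, whose weight filtration on $V_b$ depends only on $\p$. This defines a holomorphic map from the projective variety of parabolic subalgebras in the fibres of $\s$ to flag bundles of $V$, and the map is algebraic by GAGA. Consequently, a saturated subsheaf $\p\subset\s$ with parabolic general fibre determines a $G$-filtration $F$ with $\zeta_F=0$ and $F^i\s=\p^{\lceil i/d\rceil}$, where all terms are saturated.

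\begin{lemma}\label{parabolic}
\begin{enumerate}
\item If $\s$ is not semistable, there is a $G$-filtration with $W_1(\X_F)<0$.
\item If $\s$ is semistable, there is a $G$-filtration such that $\zeta_F=0$, every $F^i\s_\alpha$ has degree zero, and $(\gr\s)^{**}$ is polystable.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Take $\p=N^0$. By \eqref{HN} it is a subalgebra, and $\p^\perp=N^{>0}\neq0$ is a subalgebra of ad-nilpotent elements. At a general point, $\p^\perp$ lies in the nilradical of a Borel subalgebra. Taking orthogonal complements, $\p$ contains that Borel subalgebra, and so is parabolic.

For $i\geq1$, the sheaf $\p^i$ is the saturation of the image of $(N^{>0})^{\otimes i}$, so all its Harder--Narasimhan slopes are positive. Each non-zero summand $\p^i\cap\s_\alpha$ thus has positive degree. Its orthogonal complement $\p^{1-i}\cap\s_\alpha$ in $\s_\alpha$ has the same degree. Now apply Proposition \ref{weight}.

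(ii) We use a Tannakian argument, in the manner of \cite[\S6]{Sim}. Reflexive semistable sheaves of degree zero form an abelian category. Indeed, the image of a morphism between them has degree zero, so it agrees with its saturation in codimension one, and the cokernel is the double dual of the quotient by this saturation. The subobjects are the saturated subsheaves of degree zero, and the semisimple objects are the polystable sheaves. With the reflexive tensor product this category is rigid, and the generic fibre is a fibre functor over $\CC(B)$.

By \cite[Cor.~6.20]{Del}, a Tannakian category over $\CC$ generated by one object has a fibre functor over $\CC$. Any two fibre functors become isomorphic after a field extension \cite[\S1]{Del}. So the subcategory generated by $\s$ is the category of representations of a linear algebraic group $\Pi$. The object $\s$ corresponds to a semisimple Lie algebra $\s_0$, with $\Pi\subset\Aut(\s_0)$.

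Let $\Pi_u$ be the unipotent radical of $\Pi$. By the Borel--Tits theorem \cite[\S3]{BT}, there is a parabolic subgroup of $\Aut(\s_0)^0$ whose unipotent radical contains $\Pi_u$, and which is preserved by every automorphism preserving $\Pi_u$. The canonical filtration of its Lie algebra is $\Pi$-invariant, and $\Pi_u$ acts trivially on the associated graded space. The latter is therefore a semisimple representation of $\Pi$. Translating back, we obtain a generically parabolic $\p\subset\s$ such that every $\p^i$ has degree zero and $(\gr\s)^{**}$ is polystable. The summands $\p^i\cap\s_\alpha$ have non-positive degree by semistability, so each has degree zero.
\end{proof}

\begin{proposition}\label{necessary}
If the fibration is semistable, then $\Fut$ vanishes on $H^0(B,\z)$ and $\s$ is semistable. If the fibration is polystable, then $\s$ is polystable.
\end{proposition}

\begin{proof}
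If $\Fut(\zeta)\neq0$ for some $\zeta\in H^0(B,\z_\QQ)$, then a multiple of $\zeta$ or of $-\zeta$ gives a product degeneration with $W_0=0$ and $W_1<0$. Together with Lemma \ref{parabolic}(i), this proves the first claim.

For the second, take $F$ as in Lemma \ref{parabolic}(ii). Then $W_0(\X_F)=W_1(\X_F)=0$, so $X^0$ is isomorphic to $X$ as a polarised fibration over a big open set. Hence $\s\cong\gr\s$ over a big open set, and so $\s\cong(\gr\s)^{**}$ is polystable.
\end{proof}

\subsection{Arbitrary degenerations}

For the converse we must control all degenerations. Let $\X$ be normal with $W_0=0$. Over a dense Zariski open set $U_0\subset B^\circ$, the map $\X\to B\times\CC$ is flat and each $\X_b$ is a normal test configuration. By \eqref{W1} and (K4), each such $\X_b$ is a product. In particular $\X$ is smooth over $U_0\times\CC$. What remains to be controlled is the part of $\X_0$ lying over $B\setminus U_0$.

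We begin over a curve $C$, where expanding $\bar S_j$ gives
\begin{equation}\label{S1}
S_1\cdot\deg L\cdot H_b^{[m]}=-\big(S\,H^{[m+1]}+K_{X/C}\cdot H^{[m]}\big)-\deg K_C\cdot H_b^{[m]}.
\end{equation}

\begin{lemma}\label{curve}
Suppose that $B=C$ is a curve with $S_1<0$, that $\s$ is semistable, and that $\Fut$ vanishes on $H^0(C,\z)$. Then every degeneration with $W_0=0$ has $W_1\geq0$.
\end{lemma}

\begin{proof}
\emph{Step 1: the metric on the base.} Fix a relatively cscK metric $h$, and let $\bar\theta$ be the fibrewise mean of $\theta_h$. As $C$ is a curve, the two-form $\beta=\bar\theta\,\omega_C$ does not depend on $\omega_C$. By Corollary \ref{decouple}(iii), it is unchanged when $h$ is replaced by any $g^*h$. Averaging \eqref{expansion} shows that $c_1(C)+[\beta]=S_1c_1(L)$. Since $S_1<0$, the Aubin--Yau theorem gives $\omega_C\in c_1(L)$ with $\Ric\omega_C+\beta=S_1\omega_C$. That is, $S(\omega_C)+\bar\theta=S_1$. We use this $\omega_C$ from now on.

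\emph{Step 2: approximate solutions.} Take $F$ as in Lemma \ref{parabolic}(ii). By Lemma \ref{cartan}, $\gr\s$ has a flat Cartan metric. The eigenspaces of $\ad\xi_h$ give a smooth isomorphism of Lie algebra bundles $\s\cong\gr\s$. Under it $\bar\partial_\s=\bar\partial_{\gr\s}+\psi$, where $\psi$ strictly raises the grading. Composing with the automorphism acting by $\delta^i$ on $\gr^i\s$ replaces $\psi$ by a form which is $O(\delta)$ in $C^1$. Pulling back the flat metric, we obtain Cartan metrics on $\s$ with $\sup|R|\to0$ as $\delta\to0$.

Induce these by metrics of the form $g^*h$, and make $\Theta|_\z$ vanish as in the proof of Proposition \ref{analytic}. By \eqref{eta}, for any $\varepsilon>0$ we may then assume that $\|p\theta_h\|<\varepsilon$, where the norm is that of $L^2(X,\omega^{[m]}\wedge\omega_C)$.

\emph{Step 3: the Calabi functional.} Let $\mathcal D$ be the fibrewise linearisation of the scalar curvature at $\omega$. On each fibre it is elliptic and self-adjoint, and its kernel consists of the real holomorphy potentials. Over $C^\circ$ these kernels have constant dimension, and $\theta_h-\bar\theta-p\theta_h$ is orthogonal to them. So there is a smooth $f_0$ on $\pi^{-1}(C^\circ)$ with $\mathcal Df_0=-(\theta_h-\bar\theta-p\theta_h)$.

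Let $f=\chi f_0$, where $\chi\colon C\to[0,1]$ is smooth, vanishes near the finite set $C\setminus C^\circ$, and equals one outside a small neighbourhood of it. Then
\[
\theta_h-\bar\theta+\mathcal Df=\chi\,p\theta_h+(1-\chi)(\theta_h-\bar\theta),
\]
and this has norm less than $2\varepsilon$ if the neighbourhood is small enough. By \eqref{expansion} and Step 1, the metrics $\omega_j=j\omega_C+\omega+j^{-1}dd^cf$ satisfy
\[
S(\omega_j)-\bar S_j=j^{-1}(\theta_h-\bar\theta+\mathcal Df)+O(j^{-2}).
\]
Their volume forms are $j(1+O(j^{-1}))\,\omega^{[m]}\wedge\omega_C$, so $\|S(\omega_j)-\bar S_j\|_{L^2(\omega_j)}\leq3\varepsilon j^{-1/2}$ for $j\gg0$.

Now let $\X$ be a degeneration with $W_0=0$. The direct images on $C$ of the powers of $\cH|_{\X_0}$ form a finitely generated $\cO_C$-algebra, and $\CC^*$ acts trivially on $L$. The weights on $H^0(\X_0,k(jL+\cH))$ are therefore bounded by $Ak$, with $A$ independent of $j$. Also $a_0=O(j)$. By (K3),
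\[
W_1+O(j^{-1})=\DF(\X,jL+\cH)\geq-A'\varepsilon,
\]
where $A'$ depends on neither $j$ nor $\varepsilon$. Let $j\to\infty$ and then $\varepsilon\to0$.
\end{proof}

A ramified base change now removes the assumption on $S_1$ and gives a strict inequality.

\begin{proposition}\label{vertical}
Let $B$ have any dimension. Suppose that $\s$ is semistable and that $\Fut$ vanishes on $H^0(B,\z)$. If $\X$ is a normal degeneration with $W_0=0$, then $W_1\geq0$. The inequality is strict if some irreducible component of $\X_0$ maps onto a divisor in $B$.
\end{proposition}

\begin{proof}
Let $C$ be a general complete intersection curve of large degree. Then $\s|_C$ is semistable. By the Lefschetz theorem $\pi_1(C)\to\pi_1(B)$ is surjective, so $H^0(C,\z)=H^0(B,\z)$. By \eqref{restrict}, the hypotheses therefore pass to $X_C\to C$. A component of $\X_0$ mapping onto a divisor has fibres of dimension at least $m+1$, and so it gives a divisor of $\X_C$ which is contracted to a point of $C\times\CC$. It thus suffices to treat $B=C$.

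Put $\Sigma=C\times\PP^1$. The map $\bar\X\to\Sigma$ is smooth outside finitely many points $(b,0)$. Choose a double cover $C'\to C$ which is branched at all of these $b$, and at many other points. Under this base change the bracket in \eqref{S1} doubles, while $\deg K_{C'}$ grows with the number of branch points. So we may assume that $X'=X\times_CC'\to C'$ has $S_1<0$.

The pullback of $\s$ is semistable. As the cover is branched, $\pi_1(C')\to\pi_1(C)$ is surjective, so $\z$ acquires no new sections. The form $\theta_h\,\omega_C$ is compatible with base change, so $\Fut$ doubles. Hence Lemma \ref{curve} applies to $X'\to C'$.

Let $\Sigma'=C'\times\PP^1\to\Sigma$ be the product of this cover with $t\mapsto t^2$, and let $\bar\X'$ be the normalisation of $\bar\X\times_\Sigma\Sigma'$. The map $\nu\colon\bar\X'\to\bar\X$ is finite of degree four. The pair $(\bar\X',\nu^*\cH)$ is a compactified degeneration of $X'$. Its general fibre over $C'$ is a product, so $W_0(\X')=0$, and the normalisation $\cH_b^{m+1}=0$ is preserved.

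Where $\bar\X\to\Sigma$ is smooth, the relative canonical bundle commutes with base change. The ramification formula therefore reads
\[
K_{\bar\X'/\Sigma'}=\nu^*K_{\bar\X/\Sigma}-\sum_{D'}d_{D'}D',
\]
where $D'$ runs over the prime divisors contracted to points of $\Sigma'$. To compute $d_{D'}$, let $D=\nu(D')$ lie over $(b,0)$. Let $\ell$ be the ramification index of $\nu$ along $D'$, and let $z$ be a coordinate at $b$. The ramification divisor of $\Sigma'\to\Sigma$ is locally cut out by $\sqrt z\sqrt t$, and $\ord_Dz$ and $\ord_Dt$ are both at least one. So
\[
d_{D'}=\frac{\ell}{2}\big(\ord_Dz+\ord_Dt\big)-(\ell-1)\geq1 .
\]
By Lemma \ref{curve}, \eqref{W1} and the projection formula,
\[
0\leq W_1(\X')=4W_1(\X)-\sum_{D'}d_{D'}\,D'\cdot(\nu^*\cH)^{[m+1]}.
\]
Each $D'$ is contracted to a point, so $\nu^*\cH$ is ample on it, and every term of the sum is positive. The sum is non-empty whenever $\X$ has a contracted divisor.
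\end{proof}

\begin{lemma}\label{identify}
Let $\X$ be a normal degeneration with $W_0=0$, such that no component of $\X_0$ maps onto a divisor in $B$. Then there is a $G$-filtration $F$ such that $\X$ and $\X_F$ are isomorphic, as polarised degenerations, over a big open set.
\end{lemma}

\begin{proof}
Every fibre of $\X$ over $U_0\times\CC$ is isomorphic to some $(X_b,H_b)$. So over $U_0\times\CC$ the direct image of $\cH$ is an equivariant vector bundle which commutes with base change, and $\X$ embeds in its projectivisation. This bundle is the Rees module of a filtration of $V|_{U_0}$ by subbundles. Since $\X_b$ is a product, the filtration of $V_b$ is the weight filtration of a one-parameter subgroup of $G_b$. Extending by saturation gives a $G$-filtration $F$ with $\X\cong\X_F$ over $U_0$. This isomorphism agrees with the given identifications over $B\times\CC^*$.

Remove from $U_F$ the images of those components of $\X_0$ which do not dominate $B$. By hypothesis, the result is a big open set $U$. Over $U$, every component of the central fibre of either degeneration dominates $U$. The polarised isomorphism is therefore defined outside subsets of codimension at least two in $\X|_U$ and in $\X_F|_U$. Both varieties are normal, so the direct images on $U\times\CC$ of all powers of the two polarisations agree. Taking the relative Proj extends the isomorphism over $U$.
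\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Proposition \ref{analytic} gives the equivalence of (i) and (iii). Proposition \ref{necessary} shows that (ii) implies (iii), and gives the forward implication of the last statement.

Suppose that $\s$ is semistable and that $\Fut$ vanishes on $H^0(B,\z)$. By (K1), normalisation does not increase the pair $(W_0,W_1)$ in the lexicographic order. For normal degenerations, $W_0\geq0$ by \eqref{W1} and (K4), and Proposition \ref{vertical} gives $W_1\geq0$ when $W_0=0$. So the fibration is semistable.

Finally assume (iii), and let $\X$ have $W_0=W_1=0$. By what we have just shown, its normalisation has the same invariants, so we may assume that $\X$ is normal. By Proposition \ref{vertical} and Lemma \ref{identify}, $\X$ agrees with some $\X_F$ over a big open set. Then $W_1(\X_F)=0$ by \eqref{restrict}. As $\Fut(\zeta_F)=0$ and every $\deg F^i\s_\alpha$ is non-positive, Proposition \ref{weight} forces all these degrees to vanish.

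Choose $h$ inducing a Hermite--Einstein Cartan metric on $\s$. Each $F^i\s$ is a saturated subsheaf of degree zero in a polystable bundle of degree zero, so it is a direct summand. Holomorphic endomorphisms of $\s$ are parallel, so each $F^i\s$ is a parallel subbundle. On $U_F$, the endomorphism $\ad\xi_h$ is Hermitian and has weight filtration $F^\bullet\s$. It therefore equals $i$ on the orthogonal complement of $F^{i+1}\s$ in $F^i\s$, and so it is parallel.

It follows that the $\s$-component of $\xi_h$ is holomorphic. Its central component is locally constant in adapted trivialisations. So $\xi_h$ is a holomorphic section of $\g$ over $U_F$, and it extends to $B$ by Hartogs' theorem. The identity $\exp(2\pi\ii\,\xi_h)=1$ extends by continuity. Thus $\xi_h$ generates a $\CC^*$-action on $(X,H)$ over $B$ whose weight filtration is $F$. Hence $\X_F$ is a product degeneration, which proves (ii).
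\end{proof}

\begin{remark}
The theorem is insensitive to the finer points of Definition \ref{def:stab}. From (iii) we obtained a product degeneration defined over all of $B$. To deduce (iii), we tested only degenerations which are smooth over a big open set and non-trivial on the general fibre, and we used only that the central fibre of a product is isomorphic to $X$.
\end{remark}

\begin{proof}[Proof of Corollary \ref{total}]
Since $(X,H)$ has discrete automorphism group, $H^0(B,\z)=0$. If $\s$ is polystable, Theorem \ref{main} gives an optimal symplectic connection with respect to the twisted cscK metric. Under the remaining hypotheses, \cite[Thm.~1.2]{DS1} then produces a cscK metric in $jL+H$ for $j\gg0$. If $\s$ is not semistable, Lemma \ref{parabolic}(i) gives a degeneration with $\DF(\X_F,jL+\cH)<0$ for all $j\gg0$, and (K4) rules out a cscK metric.
\end{proof}

\end{document}
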